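# Big Algebras for Symplectic Resolutions and the Intersection Cohomology of Quiver Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hausel's big algebra makes the equivariant intersection cohomology of an affine Schubert variety into a ring. We construct rings of this kind from Gromov–Witten theory. For an arbitrary conical symplectic resolution, we describe the specialization of equivariant quantum cohomology at a real singular point of the quantum connection. We deduce that, for every quiver, the equivariant intersection cohomology of an affine Nakajima variety with non-empty regular locus is a graded commutative ring. Up to torsion, this proves a conjecture of McBreen and Proudfoot for these varieties. For slices in the affine Grassmannian, the construction recovers the big algebra over the field of equivariant parameters.

## 1 Introduction

Intersection cohomology has no cup product in general. Hausel [15], building on Feigin, Frenkel and Rybnikov [14], found that affine Schubert varieties are an exception: their equivariant intersection cohomology is a commutative ring, the *big algebra*. In type $A$, Ngo [27] wrote down its generators and related them to a Bethe subalgebra of the Yangian. Both constructions come from representation theory, and neither shows which property of the singularities produces a ring.

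Many slices in the affine Grassmannian have symplectic resolutions. McBreen and Proudfoot [25] conjectured that the intersection cohomology of any cone with such a resolution is a ring, obtained by setting $q=1$ in the quantum cohomology of the resolution. They proved this for hypertoric varieties. The difficulty is that the quantum product has poles at $q=1$, and that formulas are usually available only for multiplication by divisors.

In this paper we control these poles for all cohomology classes at once. We first recall the specialization in question.

### 1.1 Specializations of quantum cohomology

Let $\pi\colon Y\to X$ be a conical symplectic resolution with an action of a torus $T$ that contains the conical action. Let $\hbar$ be the weight of the symplectic form. Put
$$R=H_T^*(\mathrm{pt}),\qquad H=H_T^*(Y),\qquad \Lambda=H_2(Y,\mathbb Z)/\text{torsion}.$$
Since $\pi$ is semismall, there is a canonical decomposition $H=IH_T^*(X)\oplus H^{\mathrm{exc}}$, where the second summand comes from the singular locus.

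Let $\mathscr P$ be the $R[\Lambda]$-subalgebra of the small quantum cohomology ring generated by $H$. A *real point* is a character $q_0\colon\Lambda\to\mathbb R^\times$. It defines a maximal ideal $\mathfrak m\subset\mathbb C[\Lambda]$, and we set
$$\mathscr A(q_0)=(\mathscr P/\mathfrak m\mathscr P)\big/(R\text{-torsion}).$$
This is a graded commutative $R$-algebra with a natural $R$-linear map $\psi\colon H\to\mathscr A(q_0)$.

The conjecture [25, Conjecture 2.5] concerns a point $q_0=(-1)^\kappa$ with $\kappa\in H^2(Y,\mathbb Z/2)$. It says that $\psi$ is surjective with kernel $H^{\mathrm{exc}}$. In [25] one divides only by the annihilator of $\hbar$; we always divide by all torsion.

### 1.2 Main results

**Theorem 1.1** (Theorem 6.1). *Let $X=\mathfrak M_0(v,w)$ be an affine Nakajima variety of an arbitrary quiver, with non-empty regular locus, and let $Y=\mathfrak M(v,w)$. Then $\psi$ restricts to an isomorphism $IH_T^*(X)\simeq\mathscr A((-1)^\kappa)$. In particular, $IH_T^*(X)$ and $IH^*(X)$ are graded commutative rings.*

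For affine quivers, the varieties $X$ are Uhlenbeck spaces of instantons on $\mathbb C^2$ modulo a finite group. For cyclic quivers they include the type $A$ slices in the double affine Grassmannian [5]. Their rings can therefore be viewed as big algebras in affine type $A$.

Theorem 1.1 follows from a general statement. Along a generic line through $q_0$, we show that the quantum connection has at most a simple pole. We denote its residue by $\hbar\Gamma$.

**Theorem 1.2** (Theorems 4.3 and 5.5). *Let $Y\to X$ be any conical symplectic resolution and $q_0$ any real point.*

1. *We have $H=\ker\Gamma\oplus\operatorname{im}\Gamma$ and $IH_T^*(X)\subset\ker\Gamma$.*
2. *The kernel of $\psi$ is $\operatorname{im}\Gamma$, and $\psi$ becomes surjective after inverting $\hbar$.*
3. *Suppose that the symplectic subtorus of $T$ has finitely many fixed points on $Y$, or that $Y$ is as in Theorem 1.1. Then $\psi$ is surjective, so $\ker\Gamma$ is a graded commutative $R$-algebra.*

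We do not know whether (3) holds without its hypothesis. The inclusion in (1) can be strict: the conjectured description of $\ker\psi$ fails for $\operatorname{Hilb}^3(\mathbb C^2)$ (Example 6.4).

For simply laced slices with minuscule convolution resolutions, the inclusion is an equality at the point $q=1$. Over $\operatorname{Frac}R$, the resulting ring is the quantum big algebra acting on a weight space (Theorem 6.2).

### 1.3 Related works

Ring structures were known for hypertoric varieties [3, 25] and for affine Grassmannian slices [15], which include the quiver varieties of finite type $A$. The role of the kernel of the residue parallels the examples of extremal transitions in [19]. The link between the quantum cohomology of slices and Gaudin algebras at generic $q$ is due to Danilenko [10]; see also [16, 22].

Our main new tool is a polynomiality theorem for twisted three-point invariants (Theorem 3.1). Its proof obtains transversality by deforming an integrable complex structure, an idea we take from Pardon [29]. We also use shift operators [6, 17, 24], localization on Givental's cone [7, 8, 13, 18], and the description of the Maulik–Okounkov Lie algebra in [2, 11].

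### 1.4 Contents

Section 2 fixes notation. In Section 3 we prove the polynomiality theorem. In Section 4 we compute $\mathscr A(q_0)[\hbar^{-1}]$, and in Section 5 we remove $\hbar$ from the denominators. Section 6 treats quiver varieties, slices and examples. Appendix A proves a lemma used in Section 5.

## 2 Notation and preliminaries

### 2.1 Symplectic resolutions

Let $\dim Y=2n$ and $K=\operatorname{Frac}R$. Write $R=R_0[\hbar]$ for a graded polynomial ring $R_0$. The module $H$ is free over $R$, and we write operators as matrices in a homogeneous basis. Localization gives a perfect pairing $(\,,)$ on $H_K=H\otimes_RK$.

Fix a cocharacter $\sigma$ of $T$ that contracts $X$ to a point, and put $k=\langle\hbar,\sigma\rangle>0$. After replacing $\sigma$ by a multiple, we assume $k\ge2n$.

By [21], $X$ has finitely many symplectic leaves. They are the components of $X_i\setminus X_{i+1}$, where $X_0=X$ and $X_{i+1}=(X_i)_{\rm sing}$. The symplectic form of a leaf extends to a regular form on any resolution of its closure.

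Let $\Pi\colon\mathcal Y\to\mathcal X$ be the twistor deformation of $\pi$ for an ample class; see [4, Section 2]. It is a $T$-equivariant family over a line of weight $\hbar$, and $\mathcal Y$ is smooth and relatively symplectic. The variety $\mathcal X$ is affine, and $\Pi$ is projective and is an isomorphism exactly over $\mathcal X\setminus X_1$. For a leaf $S\subset X_1$ of codimension $2c$ in $X$, semismallness gives
$$\dim\Pi^{-1}(x)\le c\quad(x\in S),\qquad \operatorname{codim}_{\mathcal Y}\Pi^{-1}(S)\ge c+1\ge2.\tag{2.1}$$

A *Steinberg operator* is an endomorphism of $H$ given by a $2n$-dimensional cycle on $Y\times_XY$. It preserves degrees, and it kills $IH_T^*(X)$ if the cycle lies over $X_1$. The intersection forms of $\pi$ are definite [12]. Hence a real symmetric cycle acts diagonalizably, with real eigenvalues.

### 2.2 The quantum product

Choose a $T$-fixed point $p_0$, and lift divisor classes to $H$ so that they vanish at $p_0$. For a divisor class $D$, put $\partial_Dq^\beta=\langle D,\beta\rangle q^\beta$.

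The quantum product $*$ is homogeneous, with $\deg q=0$. All invariants of positive degree are divisible by $\hbar$, and
$$C_D:=D*{}=D\cup{}+\hbar\sum_{\beta\ne0}\langle D,\beta\rangle q^\beta L_\beta,\tag{2.2}$$
where the $L_\beta$ are Steinberg operators of rational symmetric cycles lying over $X_1$ [6].

Call a real ample class $D$ *generic* if $\langle D,\cdot\rangle$ is injective on $\Lambda$. We regard $q$-series as elements of the Novikov field, in which only finitely many terms satisfy any given upper bound on $\langle D,\beta\rangle$.

### 2.3 The shift operator

For a $T$-variety $W$, let $W_\sigma\to\mathbb P^1$ be the bundle associated with $\sigma$, normalized so that a line of weight one gives $\mathcal O(1)$. Identify section classes of $Y_\sigma$ with $\Lambda$ using the section through $p_0$.

Fix distinct points $p_1,p_2,p_3\in\mathbb P^1$. Let $M_\beta(Y)$ be the space of genus zero stable maps to $Y_\sigma$ of section class $\beta$, with three marked points lying over the $p_i$. By the splitting axiom,
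$$\sum_\beta q^\beta\int_{[M_\beta(Y)]^{\rm vir}}\mathrm{ev}_1^*a\;\mathrm{ev}_2^*b\;\mathrm{ev}_3^*c=(u,\,a*b*c),\tag{2.3}$$
where $u$ is the Seidel element of $Y_\sigma$. Integrals are defined by localization, so $u$ has coefficients in $H_K$.

We need two standard facts; see [24, Chapter 8] and [17, Section 3]. First, the operator $U=u*{}$ is invertible. Second, there is a shift operator $(U+zU_1+\cdots)e^{z\delta}$ that commutes with every $z\partial_D+C_D$. Here $\delta$ is differentiation of the equivariant parameters along $\pm\sigma$, so $\delta\hbar=\pm k$; the sign will not matter. The terms linear in $z$ give
$$\partial_DU-U\,\delta C_D=[U_1,C_D].\tag{2.4}$$

## 3 Polynomiality of twisted invariants

**Theorem 3.1.** *For all $a,b\in H$, the element $u*a*b$ lies in $H_K[\Lambda]$.*

In particular, $U$ and $U\circ(a*{})$ are matrices of Laurent polynomials, so the quantum product is rational in $q$. Its structure constants have bounded degree in the equivariant parameters. By interpolation, they lie in $R\otimes\mathbb C(\Lambda)$.

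We must show that almost all terms of (2.3) vanish. The space $M_\beta(Y)$ is the zero fiber of $M_\beta(\mathcal Y)\to H^0(\mathcal O(k))$, so the integrals for $Y$ and $\mathcal Y$ differ by the factor $\hbar^{k+1}$. We work with $M_\beta(\mathcal Y)$, which has virtual dimension
$$\nu=2n+1+(n+1)k.$$

### 3.1 Deforming the bundle

Choose $T$-homogeneous generators $v_i$ of the $\mathbb C[\mathcal X]$-module of vector fields on $\mathcal Y$, and let $V$ be the $T$-module with basis $v_i$. These fields descend to $\mathcal X$. Their local flows preserve $X_1$, hence each $X_i$ with $i\ge1$, and each leaf in $X_1$.

Embed $\mathcal X$ in a $T$-module $E$ with positive $\sigma$-weights, and extend the $v_i$ to homogeneous fields on $E$. Choose homogeneous $f_{ij}^l\in\mathbb C[E]$ such that $[v_i,v_j]=\sum_l f_{ij}^lv_l$ on $\mathcal Y$.

Let $(W,W^\circ)$ be one of the following pairs:

- $W=\mathcal Y$ and $W^\circ=\mathcal X\setminus X_1$;
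- $W$ is the functorial resolution [23] of the closure of a leaf $S\subset X_1$, and $W^\circ=S$.

The torus and the fields $v_i$ act on $W$. The fields span the tangent spaces over $W^\circ$; for a leaf this follows by considering Hamiltonian fields.

Let $B$ be a finite-dimensional $T$-stable space of smooth $(0,1)$-forms on $\mathbb P^1$ with values in $V_\sigma$. Write $\eta\in B$ locally as $\sum\eta_iv_i\,d\bar x$. Change the complex structure of $W_\sigma\times B$ by replacing the antiholomorphic field $\partial_{\bar x}$ with $\partial_{\bar x}+\sum\eta_iv_i$. The new structure is integrable, because the $v_i$ are holomorphic and $\mathbb P^1$ is a curve.

Call the resulting complex manifold $\mathbf W$. Its holomorphic sections over $\eta$ are the solutions of
$$\partial_{\bar x}s=\sum_i\eta_i\,v_i(s).\tag{3.1}$$
The same construction for $E$ gives a manifold $\mathbf E$ and proper holomorphic maps $\mathbf W\to\mathbf E$.

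Let $\mathbf Z\to B$ be the Douady space of pairs $(\bar s,\eta)$, where $\bar s$ is a holomorphic section of $\mathbf E$ over $\eta$. Its zero fiber is the vector space $Z=H^0(E_\sigma)$, which $\sigma$ contracts to the origin. Below, $P$ denotes either $\{p_1,p_2,p_3\}$ or any single point of $\mathbb P^1$.

**Lemma 3.2.** *One can choose $B$ and a $T$-stable open neighborhood $\mathbf Z^\circ$ of $Z$ with the following property. Consider solutions $(s,\eta)$ of (3.1) that lie over $\mathbf Z^\circ$ and meet $W^\circ$. They form a manifold of dimension*
$$\dim B+\dim W+\deg s^*TW,$$
*on which evaluation at $P$ is a submersion.*

*Proof.* The linearization of (3.1) is $(\dot s,\dot\eta)\mapsto\bar\partial_s\dot s-\rho(\dot\eta)$. Here $\rho\colon V_\sigma\to s^*TW$ evaluates vector fields, and $\bar\partial_s$ is the holomorphic structure of $s^*TW$. Differentiating $v_j(s)$ gives
$$\bar\partial_s(v_j(s))=\sum_i\eta_i[v_i,v_j](s)\,d\bar x.$$
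Hence $\rho$ is holomorphic if $V_\sigma$ is given the structure $\bar\partial v_j=\sum_{i,l}\eta_if_{ij}^l(\bar s)v_l\,d\bar x$. This structure depends only on $(\bar s,\eta)\in\mathbf Z$, and it is the standard one when $\eta=0$.

Let $\mathbf Z^\circ$ be the set where, for every $P$, no non-zero meromorphic $V_\sigma^*$-valued $1$-form with at most simple poles on $P$ annihilates $B$. This condition is $T$-invariant. It is open, because it expresses the surjectivity of a compact family of Fredholm operators. For $\eta=0$ the forms in question make up a compact family modulo scalars, independent of $\bar s$. So $Z\subset\mathbf Z^\circ$ if $B$ is large enough.

Now consider the linearization together with the map $\dot s\mapsto\dot s|_P$. Its cokernel is dual to the space of meromorphic $s^*T^*W$-valued $1$-forms $\phi$ with at most simple poles on $P$ that annihilate $\rho(B)$. Over $\mathbf Z^\circ$, such a form satisfies $\rho^*\phi=0$. Since $\rho$ is generically surjective, $\phi=0$. The dimension follows from Riemann–Roch. ∎

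### 3.2 Proof of Theorem 3.1

Let $\mathbf Z_{\mathcal X}\subset\mathbf Z^\circ$ be the analytic set of sections with values in $\mathcal X$. Its irreducible components are $T$-stable and locally finite. A component that meets $Z$ contains the origin, so there are finitely many such components. Remove all other components from $\mathbf Z^\circ$.

A section avoiding $X_1$ lifts uniquely to $\mathcal Y$. On each component of $\mathbf Z_{\mathcal X}$, such sections form the complement of an analytic subset, which is connected. Therefore their lifts realize only finitely many classes. Let $\beta$ be any other class.

Let $\mathbf Y$ be the manifold $\mathbf W$ for $W=\mathcal Y$, and let $\mathbf M_\beta$ be the space of three-pointed stable sections of $\mathbf Y$ over $\mathbf Z^\circ$. Since $H^1(\mathcal Y,\mathcal O)=0$, the $v_i$ lift to an ample line bundle. Thus $\mathbf Y\to\mathbf E$ is projective, and the map
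$$\Psi\colon\mathbf M_\beta\to\mathbf Z^\circ\times\mathcal Y^3$$
is proper.

The space $\mathbf M_\beta$ has an equivariant virtual class of dimension $\nu+\dim B$, whose Gysin restriction to $\eta=0$ is $[M_\beta(\mathcal Y)]^{\rm vir}$. Here we use the construction of [1] in the analytic category, with Borel–Moore homology, as in [29].

We claim that the image of $\Psi$ has dimension less than $\nu+\dim B$. A stable section consists of a section $s$ and bubbles contracted by $\Pi$. Its image under $\Psi$ is determined by $(\bar s,\eta)$, where $\bar s=\Pi\circ s$, and by three points in the fibers $\Pi^{-1}(\bar s(p_i))$. By the choice of $\beta$, the section $\bar s$ meets $X_1$.

*Case 1: $\bar s$ is not contained in $X_1$, but some $\bar s(p_i)$ lies in $X_1$.* By Lemma 3.2 and (2.1), requiring $\bar s(p_i)$ to lie in a leaf of codimension $2c$ imposes at least $c+1$ conditions. These conditions are independent for different $i$. The choice of the $i$-th point adds at most $c$ parameters, so the dimension drops.

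*Case 2: no $\bar s(p_i)$ lies in $X_1$.* Then the three points are determined by $s$. The exceptional locus has codimension at least two, so meeting it at some point of $\mathbb P^1$ imposes at least one condition.

*Case 3: $\bar s$ is contained in $X_1$.* Then $\bar s$ lies generically in a leaf $S$ of dimension $2d\le2n-2$. It lifts to a section $\tilde s$ for the resolution $W$ of $\overline S$. The top power of the symplectic form of $S$ is a regular form of weight $d\hbar$ on $W$. Its zero divisor is disjoint from $S$ and is preserved by the flows, so it gives an effective divisor in $\mathbf W$ not containing $\tilde s$. Hence $\deg\tilde s^*TW\le dk$. By Lemma 3.2, this part of the image has dimension at most
$$\dim B+2d+dk+3n\le\dim B+\nu-(2k+3-3n)<\dim B+\nu.$$

This proves the claim, so $\Psi_*[\mathbf M_\beta]^{\rm vir}=0$. Restricting to $\eta=0$, we find that $[M_\beta(\mathcal Y)]^{\rm vir}$ has zero pushforward to $Z\times\mathcal Y^3$. Therefore the term of (2.3) indexed by $\beta$ vanishes. ∎

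## 4 Specialization of the quantum product

### 4.1 Eigenvalues

Let $\chi$ be a character of the quantum ring $H_K\otimes K(\Lambda)$ with values in an algebraic closure of $K(\Lambda)$. The derivations $\partial_D$ and $\delta$ extend uniquely to that closure.

**Lemma 4.1.** *We have $\partial_D\log\chi(u)=\delta\chi(D)$ and $\partial_D\chi(D')=\partial_{D'}\chi(D)$.*

*Proof.* Let $e_\chi$ be the projector onto the generalized eigenspace of $\chi$, and let $r$ be its rank. For any derivation $\theta$, the matrix $\theta e_\chi$ is block off-diagonal. Hence
$$\operatorname{tr}(e_\chi\,\theta C_D)=r\,\theta\chi(D),\qquad \operatorname{tr}(e_\chi U^{-1}\theta U)=r\,\theta\log\chi(u).$$
Equation (2.4) is linear in $U_1$ with coefficients in $K(\Lambda)$, so we may replace $U_1$ by a solution over that field. Multiplying by $e_\chi U^{-1}$ and taking traces gives the first identity. The second follows from $\partial_DC_{D'}=\partial_{D'}C_D$. ∎

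**Proposition 4.2.** *The element $u$ is invertible in $\mathscr P_K=\mathscr P\otimes_RK$. The map $\psi\otimes K$ is surjective, and its kernel is the generalized kernel of $U(q_0)$.*

*Proof.* By Theorem 3.1, $u\in\mathscr P_K$. Suppose that it is not a unit. Then it vanishes along a prime divisor in the normalization of a component of $\operatorname{Spec}\mathscr P_K$. Let $\chi$ be a character corresponding to that component.

Write $K=K^\delta(x)$, where $K^\delta=\ker\delta$ and $\delta x=1$. Let $q_i$ be coordinates on $\operatorname{Spec}\mathbb C[\Lambda]$, with dual divisor classes $D_i$. By Lemma 4.1, we have an equality of $2$-forms relative to $K^\delta$:
$$d\log\chi(u)\wedge dx=\sum_id\log q_i\wedge d\chi(D_i).$$
The right-hand side is regular along the divisor. The left-hand side has residue $\operatorname{ord}(u)\,dx$, which is non-zero because the residue field contains $K$. This contradiction shows that $u$ is a unit.

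By Theorem 3.1, the increasing union $\bigcup_ju^{-j}*H_K[\Lambda]$ is a ring. It contains $H$ and lies in $\mathscr P_K$, so it equals $\mathscr P_K$. Its fiber at $q_0$ is obtained from $H_K$ by inverting $U(q_0)$. ∎

### 4.2 The residue

Fix a real point $q_0$ and a generic class $D$, and write $C=C_D$ and $\partial=\partial_D$. The substitution $q^\beta=q_0^\beta e^{\xi\langle D,\beta\rangle}$ embeds $\mathbb C(\Lambda)$ in $\mathbb C((\xi))$ and turns $\partial$ into $d/d\xi$.

**Theorem 4.3.** *We have $C=\hbar\Gamma/\xi+O(1)$ for a diagonalizable Steinberg operator $\Gamma$ that kills $IH_T^*(X)$. Moreover, $\ker\psi=\operatorname{im}\Gamma$.*

*Let $e$ be the spectral projector of $\xi C/\hbar$ that lifts the projector onto $\ker\Gamma$. For $a,b\in H$, the series $e(a*b)$ is regular at $\xi=0$. Its value $a\circ b$ lies in $H[\hbar^{-1}]$ and satisfies*
$$\psi(a)\psi(b)=\psi(a\circ b).\tag{4.1}$$
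*In particular, $\psi$ is surjective after inverting $\hbar$.*

*Proof.* Expand the sum in (2.2) in $\xi$. Since $q_0$ is real, the coefficients come from real symmetric cycles over $X_1$. So they are diagonalizable and kill $IH_T^*(X)$.

If the pole had order $r\ge2$, some character would satisfy $\chi(D)=\hbar\ell\xi^{-r}+\cdots$ as a Puiseux series, with $\ell\ne0$ real. Then $\delta\chi(D)$ would have a pole of order $r$. It could not be a logarithmic derivative, contrary to Lemma 4.1. So the pole is at most simple.

Every character now satisfies $\chi(D)=\hbar\ell/\xi+\cdots$ for an eigenvalue $\ell$ of $\Gamma$. Lemma 4.1 gives $\operatorname{ord}_\xi\chi(u)=\pm k\ell$. The matrix $U$ is regular at $\xi=0$, so these orders are non-negative. Hence $U$ is invertible over $K[[\xi]]$ on the image of $e$, while $U(q_0)$ is nilpotent on $\operatorname{im}\Gamma$. Proposition 4.2 now gives $\ker\psi=\operatorname{im}\Gamma$.

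By Theorem 3.1, $y=u*a*b$ is regular. Since $Ue(a*b)=ey$, the series $e(a*b)$ is regular too, and $U(q_0)(a\circ b)=e(0)y(q_0)$. Applying $\psi$ and cancelling the unit $\psi(u)$ gives (4.1).

Finally,
$$e=\frac1{2\pi i}\oint\bigl(x-\xi C/\hbar\bigr)^{-1}dx,\tag{4.2}$$
where the contour is a small circle around zero. So the coefficients of $e$ lie in $R[\hbar^{-1}]$. ∎

## 5 Removing $\hbar$ from the denominators

To show that $a\circ b\in H$, we prove that a pole of order $j$ in the quantum product is always accompanied by $\hbar^j$.

### 5.1 Tame series

Let $\mathbb I$ be the smallest subring of the complex Novikov field that contains $\mathbb C(\Lambda)$, and that contains $y$ whenever it contains $\partial y$. The following lemma is proved in Appendix A.

**Lemma 5.1.** *The expansion in $\xi$ extends to a ring homomorphism $\mathbb I\to\mathbb C((\xi))[\log\xi]$ that commutes with $\partial$.*

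Fix such an extension. An element of $\mathbb I$ has *order at least $r$* if its image lies in $\xi^r\mathbb C[[\xi]][\log\xi]$. Differentiation lowers the order by at most one. If $r\ge0$ and $\partial y$ has order at least $-r-1$, then $y$ has order at least $-r$.

Consider a series in $z$ and the equivariant parameters. We call it *tame* if, for every $r$, the coefficient of each monomial of total degree $r$ in $z$ and $\hbar$ lies in $\mathbb I$ and has order at least $-r$. Products of tame series are tame. If a tame matrix is constant in $q$ and invertible modulo $\hbar$, then its inverse is tame.

### 5.2 Restriction to a fixed component

Let $Y'$ be a conical symplectic resolution with an action of $T\times\mathbb C^\times$. Assume that the second factor preserves the symplectic form, and denote its equivariant parameter by $\zeta$. Let $\iota\colon Y\to Y'$ be one of its fixed components, with normal bundle $N=N_+\oplus N_-$ split by the sign of the weight. For a Chern root $\rho$ of $N$, let $c_\rho$ be its weight.

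We expand everything in $\zeta^{-1}$. Localization then identifies the cohomology of $Y'$ with $\bigoplus_FH_T^*(F)((\zeta^{-1}))$, summed over the fixed components. Take $q_0$ and $D$ on $Y'$, and let $C'$ be quantum multiplication by $D$ there.

Let $M(s)=1+O(z^{-1})$ be the fundamental solution of the big quantum cohomology $*_s$ of $Y$. It satisfies
$$z\partial_aM=M\circ(a*_s{}),\qquad (z\partial+D\cup{})M=M\circ(D*_s{}),$$
where $\partial_a$ differentiates $s$ in the direction $a$. Define $M'(\tau)$ similarly for $Y'$.

We use the localization theorem for Givental's cone [7, 13], combined with quantum Riemann–Roch [8]; see [18, Section 4.2]. It gives a factorization
$$\Delta^{-1}\iota^*M'(\tau)=M(s(\tau))\,\Phi(\tau).\tag{5.1}$$
Here $s$ and $\Phi$ are homogeneous, $s$ has the degree of a divisor, and $\Phi$ contains no negative powers of $z$. The Novikov variables of $Y$ are replaced by $(-1)^{\langle c_1(N_+),\beta\rangle}q^{\iota_*\beta}$. The operator $\Delta$ is cup product with the normalized Stirling series
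$$\exp\sum_\rho\Bigl[\tfrac12\log\frac{\rho}{c_\rho\zeta}\pm\Bigl(\frac{\rho\log(\rho/c_\rho\zeta)-\rho+c_\rho\zeta}{z}+\sum_{m\ge1}\frac{b_{2m}}{2m(2m-1)}\Bigl(\frac z\rho\Bigr)^{2m-1}\Bigr)\Bigr],$$
where the $b_{2m}$ are Bernoulli numbers.

To obtain (5.1), one shows by virtual $\mathbb C^\times$-localization that $z\iota^*M'(\tau)1$ lies on the twisted cone of $Y$. One then applies $\Delta^{-1}$ and differentiates in $\tau$. This uses only the properness of evaluation maps. So it applies in our setting $T$-equivariantly, without denominators from $R$.

Differentiating (5.1) and setting $\tau=0$, we get
$$z\partial\Phi+G\Phi=\Phi C',\qquad G=(D+\partial s)*_s.\tag{5.2}$$
We also find that $\Phi|_{z=0}$ intertwines each quantum multiplication on $Y'$ with a $*_s$-multiplication on $Y$.

The Chern roots of $N$ come in pairs $\rho,\hbar-\rho$, and invariants of positive degree vanish modulo $\hbar$. Therefore
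$$s\equiv0,\quad\Phi\equiv\gamma\,\iota^*\pmod\hbar,\qquad\quad s|_{q=0}\equiv\pm\hbar\sum_{\rho\in N_+}\log\frac\rho{c_\rho\zeta}\pmod{\hbar^2}.\tag{5.3}$$
Here $\gamma=1+O(\zeta^{-1})$ is a scalar multiple of the inverse Euler class of $N_-$ at $\hbar=0$.

**Lemma 5.2.** *The matrices $\Phi$ and $G$ are tame.*

*Proof.* Write $\Phi=\sum z^i\hbar^j\Phi_{ij}$, $G=\sum\hbar^jG_j$ and $C'=\sum\hbar^jC'_j$. By Theorem 4.3, each $C'_j$ has order at least $-1$. Normalize $D$ to have $\mathbb C^\times$-weight zero on $Y$. Then $G_0=D_Y$ and $C'_0=\bigoplus_F(d_F\zeta+D_F)$, where the $D_F$ are matrices over $R_0$ and $d_Y=0$.

We induct on $j$. The case $j=0$ is (5.3). For $j\ge1$, the coefficient of $z^i\hbar^j$ in (5.2) is
$$\partial\Phi_{i-1,j}+D_Y\Phi_{ij}-\Phi_{ij}C'_0+\delta_{i0}G_j\Phi_{00}=\sum_{r=1}^{j}\Phi_{i,j-r}C'_r-\sum_{r=1}^{j-1}G_r\Phi_{i,j-r}.$$
By induction, the right-hand side has order at least $-i-j$. Consider the block of columns belonging to a component $F$.

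If $d_F\ne0$, the operator applied to $\Phi_{ij}$ on the left is constant in $q$ and invertible. Upward induction on $i$ shows that $\Phi_{ij}$ has order at least $-i-j$.

If $d_F=0$, fix a power of $\zeta$. By homogeneity, its coefficient in $\Phi_{ij}$ vanishes for large $i$. We use downward induction on $i\ge1$. The equation shows that $\partial\Phi_{i-1,j}$ has order at least $-i-j$, so $\Phi_{i-1,j}$ has order at least $1-i-j$.

Finally, the equation for $i=0$ and $F=Y$ shows that $G_j\gamma$ has order at least $-j$. ∎

### 5.3 Tameness of the quantum product

**Proposition 5.3.** *If the symplectic subtorus has finitely many fixed points, then the quantum product is tame.*

*Proof.* Take for $Y'$ the given resolution, with $\mathbb C^\times$ acting through a generic symplectic cocharacter. Each fixed point $p$ gives a tame row vector $\varphi_p=\Phi|_{z=0}$, which is a common left eigenvector of all quantum multiplications. Thus
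$$\varphi_p(a*b)=\varphi_p(a)\varphi_p(b)/\varphi_p(1).$$
By (5.3), both $\varphi_p(1)$ and the matrix with rows $\varphi_p$ have tame inverses. Hence $a*b$ is tame. It is polynomial in $\zeta$, so we may set $\zeta=0$. ∎

**Proposition 5.4.** *For $Y=\mathfrak M(v,w)$ as in Theorem 1.1 and any real point, the quantum product is tame for a suitable generic $D$.*

*Proof.* Choose $l>\max_i v_i$, and let $Y'$ be the quiver variety obtained by adding $l$ framing lines at every vertex. Enlarge $T$ by the torus scaling these lines. It acts trivially on $Y$, and we denote its parameters by $t_{ic}$, where $i$ is a vertex and $1\le c\le l$.

Let $\mathbb C^\times$ act on the line $(i,c)$ with weight $c$. Then $Y$ is a fixed component of $Y'$. Modulo $\hbar$, the Chern roots of $N_+$ are $c\zeta+t_{ic}-x$, where $x$ runs over the Chern roots of the tautological bundle $\mathcal V_i$.

By [26], tautological classes generate $H^*(Y,\mathbb Z)$. So $\Lambda$ is a direct summand of the lattice of $Y'$. Hence the given real point, with the sign change in (5.1), extends to a real point for $Y'$. A generic class on $Y'$ restricts to a generic class on $Y$.

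*Step 1: the operators $A_{ic}=\hbar^{-1}(\partial s/\partial t_{ic})*_s$ are tame.* Let $\mathcal T$ be the coefficient of $z^{-1}$ in $M(s)$. It is divisible by $\hbar$, and
$$\partial\mathcal T=G-D\cup{},\qquad \partial\mathcal T/\partial t_{ic}=\hbar A_{ic}.$$
By Lemma 5.2 and one integration, the coefficient of $\hbar^j$ in $\mathcal T$ has order at least $1-j$. This proves the assertion.

*Step 2: modulo $\hbar$, the operator $A_{ic}$ is cup product with $\pm\sum_x(c\zeta+t_{ic}-x)^{-1}$.* For $q=0$ this follows from (5.3). For $\beta\ne0$, let $s_\beta$ and $g\gamma$ be the coefficients of $\hbar q^\beta$ in $s$ and in the $Y$-block of $\Phi$. Equation (5.2) gives, modulo $\hbar$,
$$\langle D,\beta\rangle(zg+s_\beta\cup{})+[D_Y,g]=\langle D,\beta\rangle\bigl(\gamma\,(L'_\beta)_{YY}\,\gamma^{-1}\mp L_\beta\bigr).$$

Stable envelopes intertwine $L'_\beta$ with an operator given by a Lagrangian cycle on the fixed locus [24, Section 4.6]. Modulo $\hbar$ they are block diagonal, and their $Y$-block is proportional to $\gamma^{-1}$ [24, Section 3.7]. So the right-hand side is independent of the $t_{ic}$.

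Differentiate the equation in $t_{ic}$. Each $\zeta$-coefficient of $\partial g/\partial t_{ic}$ is a polynomial in $z$, and the equation forces its top coefficient to vanish. Hence $\partial g/\partial t_{ic}=0$, and then $\partial s_\beta/\partial t_{ic}=0$.

*Step 3.* Set all $t_{ic}=0$, and write $p_{ir}=\sum_xx^r$. We have
$$\sum_x(c\zeta-x)^{-1}=\sum_{r\ge0}p_{ir}(c\zeta)^{-r-1}.$$
By the Vandermonde determinant, for each $r<l$ some $\mathbb C[\zeta]$-linear combination of the $A_{ic}$ is congruent to $p_{ir}\cup{}+O(\zeta^{-1})$ modulo $\hbar$.

By [26], certain monomials in these $p_{ir}$ form an $R$-basis of $H$. The corresponding monomials $Q_m$ in our operators are tame $*_s$-multiplications. The matrix with columns $Q_m1$ is constant in $q$ and invertible modulo $\hbar$. So every $a\in H$ is a tame linear combination of the $Q_m1$. The operator $a*_s{}$ is the same combination of the $Q_m$, and is therefore tame.

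Since $s$ has the degree of a divisor and is divisible by $\hbar$, it is a multiple of $1$ plus $O(\zeta^{-1})$. By the string equation, the coefficient of $\zeta^0$ in $a*_s{}$ is $a*{}$. Hence $a*{}$ is tame. ∎

**Theorem 5.5.** *In the situations of Propositions 5.3 and 5.4, the map $\psi$ is surjective.*

*Proof.* By (4.2), the projector $e$ involves only monomials $\xi^i\hbar^j$ with $i+j\ge0$. By tameness, the same holds for $a*b$. So the coefficient $a\circ b$ of $\xi^0$ in $e(a*b)$ has no negative powers of $\hbar$. By (4.1), $\psi(H)$ is a subring of $\mathscr A(q_0)$. It generates $\mathscr A(q_0)$, so the two are equal. ∎

## 6 Intersection cohomology and big algebras

It remains to decide when $\ker\Gamma=IH_T^*(X)$. In that case $\operatorname{im}\Gamma=H^{\rm exc}$, because Steinberg operators preserve the decomposition of $H$.

### 6.1 Quiver varieties

Let $\kappa$ be the canonical theta characteristic of [24].

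**Theorem 6.1.** *Suppose that $X=\mathfrak M_0(v,w)$ has non-empty regular locus, and let $q_0=(-1)^\kappa$. Then $\psi$ is surjective with kernel $H^{\rm exc}$.*

*Proof.* By Theorems 4.3 and 5.5, it suffices to compute $\ker\Gamma$. Use the standard stability condition, and shift $q$ by $q_0$. By [24, Theorem 10.2.1], the quantum part of $C$ is
$$\pm\hbar\sum_{\alpha>0}\langle D,\alpha\rangle\frac{q^\alpha}{1-q^\alpha}\,e_\alpha e_{-\alpha}+\text{scalar}.$$
Here $e_\alpha e_{-\alpha}$ denotes the sum over dual bases of root spaces of the Maulik–Okounkov Lie algebra $\mathfrak g$. Thus $\Gamma=\pm\Omega+\text{scalar}$, where $\Omega=\sum_{\alpha>0}e_\alpha e_{-\alpha}$.

By [2, Theorem B] and [11, Theorem 1.14], $\mathfrak g$ is a generalized Kac–Moody algebra, and $\bigoplus_{v'}H_T^*(\mathfrak M(v',w))$ is a direct sum of lowest weight modules. The lowest weight spaces are the summands $IH_T^*(\mathfrak M_0(v',w))$, for those $v'$ with non-empty regular locus. In particular, $\Omega$ kills $IH_T^*(X)$, so the scalar is zero.

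The complement of $IH_T^*(X)$ is spanned by vectors $x_r\cdots x_1y$ with $r\ge1$. Here $y$ is a lowest weight vector of some degree $v'$, and $x_a$ is a Chevalley generator of degree $\beta_a$.

Pass to the Crawley-Boevey quiver, which has one extra vertex for the framing. Let $(\,,)$ be its Cartan form, and put $p(\beta)=1-\frac12(\beta,\beta)$. Set $\beta_0=(v',1)$ and $\tilde v=(v,1)=\sum_{a\ge0}\beta_a$.

The usual Casimir computation [20, Sections 2.6 and 11.13] gives $[\Omega,x_a]=\pm x_ah_{\beta_a}$, where $h_{\beta_a}$ acts by the Cartan pairing with the dimension vector. Hence, up to an overall sign, $\Omega$ acts on $x_r\cdots x_1y$ by
$$-\sum_{0\le a<b\le r}(\beta_a,\beta_b)=p(\tilde v)-\sum_{a=0}^rp(\beta_a)+r.$$
All the $\beta_a$ are positive roots. By hypothesis, the preprojective algebra has a simple module of dimension $\tilde v$. So $p(\tilde v)>\sum p(\beta_a)$ by [9, Theorem 1.2], and the eigenvalue is non-zero. ∎

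### 6.2 Slices in the affine Grassmannian

Let $X=\mathcal W^\lambda_\mu$ be a slice for a simply laced group. Assume that $\lambda=\lambda_1+\dots+\lambda_m$ is a sum of minuscule coweights, as always holds in type $A$. Let $Y$ be the convolution resolution, and let $T$ be the maximal torus times loop rotation.

Danilenko [10] identifies $H_K$ with $K\otimes(V(\lambda_1)\otimes\dots\otimes V(\lambda_m))_\mu$. Up to scalars, the tautological divisors act by the trigonometric Gaudin Hamiltonians at points $z_1,\dots,z_m$ given by the Novikov variables.

Let $q_0$ be the point where all $z_i=1$. The residue there is $\pm\sum_{i<j}(\Omega^{ij}-(\lambda_i,\lambda_j))$, where $\Omega^{ij}$ is the Casimir tensor. The equivariant parameters determine the highest weight $\theta$ of a generic Verma module $M_\theta$.

**Theorem 6.2.** *The map $\psi$ identifies $IH_T^*(\mathcal W^\lambda_\mu)$ with $\mathscr A(q_0)$. After tensoring with $K$, this ring is the image of Hausel's quantum big algebra $\mathscr G(V(\lambda))$ acting on the singular vectors of weight $\theta+\mu$ in $M_\theta\otimes V(\lambda)$.*

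*Proof.* The kernel of the residue is the weight space $V(\lambda)_\mu$ of the Cartan component. By geometric Satake, it has the same rank as its direct summand $IH_T^*(X)$. So the two coincide. The fixed points are isolated, and the first assertion follows from Theorems 4.3 and 5.5.

Divisors separate the fixed points, so the quantum ring is the centralizer of the divisor operators. As in [16, 22], it therefore contains the Gaudin algebra at $0,z_1,\dots,z_m$, acting on singular vectors in $M_\theta\otimes V(\lambda_1)\otimes\dots\otimes V(\lambda_m)$.

The standard generators $g(z)$ of that algebra are regular at $z_i=1$. Their values there generate the two-point Gaudin algebra, whose image on $M_\theta\otimes V(\lambda)$ is that of $\mathscr G(V(\lambda))$. Each $g(z)$ is quantum multiplication by $g(z)1$. So on $H_K/\operatorname{im}\Gamma$, its value $g(q_0)$ is multiplication by $\psi(g(q_0)1)$.

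By the cyclicity in [15, Theorem 2.1], these operators generate an algebra of dimension $\dim V(\lambda)_\mu$. Hence they generate all of $\mathscr A(q_0)\otimes K$. ∎

### 6.3 Examples

**Example 6.3.** Let $Y=T^*\mathbb P^{m-1}$ and $f(x)=\prod_i(x-a_i)$, where the $a_i$ are equivariant parameters. In suitable normalizations, the quantum relation is $f(x)=qf(x+\hbar)$. As in [25],
$$IH_T^*(X)=R[x]\Big/\Bigl(\frac{f(x+\hbar)-f(x)}{\hbar}\Bigr).$$
For $f=x^3+c_2x+c_3$ and $\hbar=0$, the relation is $3x^2+c_2=0$. With $N_1=6x$, this is the relation $N_1^2+12c_2=0$ on the zero weight component of the big algebra of the adjoint representation of $\mathfrak{sl}_3$ [15, Section 4.2].

**Example 6.4.** Let $Y=\operatorname{Hilb}^3(\mathbb C^2)$. The Nakajima class of the partition $(3)$ lies in $H^{\rm exc}$. By [28], the quantum part of $C$ acts on it, up to constants, by
$$\hbar\Bigl(3\,\frac{y^3+1}{y^3-1}-\frac{y+1}{y-1}\Bigr),\qquad y=-q.$$
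This is regular at $q=\pm1$, so the class lies in $\ker\Gamma$ and is not killed by $\psi$. The ring of [25] surjects onto $\mathscr A(q_0)$. Hence part (2) of [25, Conjecture 2.5] fails here, for either choice of $\kappa$.

## A Proof of Lemma 5.1

Put $\Sigma=\mathbb C((\xi))[\log\xi]$. Every element of $\Sigma$ has a primitive in $\Sigma$. Both $\operatorname{Frac}\Sigma$ and the Novikov field have field of constants $\mathbb C$.

By Zorn's lemma, choose a maximal extension of the expansion map to an injective differential homomorphism $\phi\colon I\to\Sigma$, where $I$ is a differential subring of the Novikov field. Suppose that $\partial y\in I$, and let $y'\in\Sigma$ be a primitive of $\phi(\partial y)$.

If $\partial y$ has a primitive in $\operatorname{Frac}I$, then $y\in\operatorname{Frac}I$. The difference $\phi(y)-y'$ is constant, so $\phi(y)\in\Sigma$.

Otherwise, $y$ and $y'$ are transcendental over $\operatorname{Frac}I$ and its image, respectively. Indeed, the normalized trace of an algebraic primitive would be a primitive in the base field. So we may send $y$ to $y'$.

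In both cases $\phi$ extends to $I[y]$, so $y\in I$ by maximality. Therefore $\mathbb I\subset I$. ∎
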